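\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{q}}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PG{PG}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\lab{lab}

\begin{document}

\title{Large Sets of $q$-Steiner Systems\\ over All Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $q$-Steiner system $S_q(t,k,n)$ is a set of $k$-subspaces of $\F_q^n$ that covers each $t$-subspace exactly once. A large set is a partition of all $k$-subspaces into such systems. We prove that for every $k$ there is a number $n_0(k)$ such that, for every prime power $q$, every $t<k$ and every $n\ge n_0(k)$, a large set exists if and only if the divisibility conditions hold. The threshold does not depend on $q$.
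\end{abstract}

\section{Introduction}

A $t\text{-}(n,k,\lambda;q)$ \emph{design} is a set of $k$-subspaces of $\F_q^n$, the \emph{blocks}, in which every $t$-subspace lies in exactly $\lambda$ blocks. For $\lambda=1$ it is a \emph{$q$-Steiner system} $S_q(t,k,n)$.

These designs go back to Cameron \cite{Cam74} and Delsarte \cite{Del76}. Thomas \cite{Tho87} gave the first nontrivial examples with $t=2$, and Fazeli, Lovett and Vardy \cite{FLV14} showed that they exist for all $t$. The first nontrivial $q$-Steiner system with $t\ge2$ was an $S_2(2,3,13)$ found by computer \cite{BEO16}. Keevash, Sah and Sawhney \cite{KSS25} then proved that the divisibility conditions suffice for an $S_q(t,k,n)$ when $n$ is large in terms of $k$ \emph{and} $q$. The $q$-analogs of Steiner triple systems are also the subject of the recent preprint \cite{STS}.

A \emph{large set} $LS_q[N](t,k,n)$ is a partition of all $k$-subspaces into $N$ designs with the same parameters. For designs on sets, large sets exist for all $t$ by work of Teirlinck \cite{Tei87}, and general existence theorems are due to Lovett, Rao and Vardy \cite{LRV20} and Keevash \cite{Kee18}. Over finite fields, Braun, Kohnert, \"Osterg\aa rd and Wassermann \cite{BKOW14} constructed an $LS_2[3](2,3,8)$. Infinite series with $t=2$ and $N\in\{2,3\}$ followed in \cite{BKKL17,KLW18}. We know of no published nontrivial large set of simple designs with $t\ge3$, and of no published large set of $q$-Steiner systems with $2\le t<k<n$. Partitions of the latter kind are among the questions raised in \cite{KSS25}.

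For $t=1$, a large set of $q$-Steiner systems is a $(k-1)$-\emph{parallelism} of $\PG(n-1,q)$. For $k=2$ these were constructed when $n$ is a power of two \cite{Beu74}, and for all even $n$ when $q\in\{2,3,4,8,16\}$ \cite{Bak76,XF22}.

We determine when large sets of $q$-Steiner systems exist in all large dimensions, for all finite fields at once.

\begin{thm}\label{thm:main}
For every $k\ge2$ there is a number $n_0(k)$ with the following property. If $q$ is any prime power, $1\le t<k$ and $n\ge n_0(k)$, then the following are equivalent.
\begin{enumerate}
\item[(i)] The $k$-subspaces of $\F_q^n$ can be partitioned into systems $S_q(t,k,n)$.
\item[(ii)] $\qbinom{k-i}{t-i}$ divides $\qbinom{n-i}{t-i}$ for $0\le i\le t$.
\item[(iii)] $(n-t)\bmod d\ \ge\ (k-t)\bmod d$ for every positive integer $d$ that divides one of $k-t+1,\dots,k$.
\end{enumerate}
\end{thm}

The independence of $q$ calls for a new method. For fixed $n$ and growing $q$, a block contains a power of $q$ many $t$-subspaces, while the logarithm of the number of blocks is only $O(\log q)$. The random greedy process used in \cite{KSS25} is not available in this range. We construct almost all blocks algebraically instead, from rank-metric codes with prescribed interpolation properties.

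Several ideas come from earlier work. Treating the colors as additional vertices is as in \cite{Kee18}. The scheme of an algebraic template, signed designs and local exchanges is due to Keevash \cite{Kee14}, and was adapted to subspaces, using extension fields, in \cite{KSS25}. Separating overlapping blocks by labels goes back to Wilson \cite{Wil74}. The main new ingredients are the labels of Section~\ref{sec:codes}, which need only boundedly many dimensions for all $q$, and the constructions built on them.

\section{The Construction of Large Sets}\label{sec:construction}

Put $r=k-t$. All constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$. Dimensions and linear maps are over $\F_q$ unless stated otherwise. Counting the blocks through an $i$-subspace shows that (i) implies (ii). We call $n$ \emph{admissible} if (ii) holds. The next lemma is probably known.

\begin{lem}\label{lem:div}
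For $n\ge k$, conditions (ii) and (iii) are equivalent. In particular, admissibility depends only on $n$ modulo $k!$.
\end{lem}

\begin{proof}
Put $a=n-t$, and let $\nu_d(a,s)=\lfloor((a\bmod d)+s)/d\rfloor$ be the number of multiples of $d$ among $a+1,\dots,a+s$. With the cyclotomic polynomials $\Phi_d$, condition (ii) says that
\[
\prod_{i=1}^s\frac{q^{a+i}-1}{q^{r+i}-1}=\prod_d\Phi_d(q)^{\nu_d(a,s)-\nu_d(r,s)}
\]
is an integer for all $s\le t$. Under (iii) no exponent is negative.

Suppose (iii) fails for $d$. Then $d\ge2$, and $s=d-(r\bmod d)\le t$ gives $\nu_d(r,s)=1$ and $\nu_d(a,s)=0$. Let $p$ be a prime divisor of $\Phi_d(q)$. Every $d'$ with $p\mid\Phi_{d'}(q)$ is the order of $q$ modulo $p$ times a power of $p$, so $d'\mid d$ or $d\mid d'$. In the first case $d'\mid r+s$, so $\nu_{d'}(r,s)=\lceil s/d'\rceil\ge\nu_{d'}(a,s)$. In the second case $\nu_{d'}(a,s)=0$. Hence $p$ occurs in the product with negative exponent.
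\end{proof}

From now on $n$ is admissible and large in terms of $k$. We have to prove (i).

\paragraph{A matching problem.}
A \emph{split space} is a vector space with a given decomposition $D=D_1\oplus D_2$. A subspace $A_1\oplus A_2$ with $A_i\le D_i$ is \emph{split}, of \emph{type} $(\dim A_1,\dim A_2)$. A \emph{vertex} is a split subspace of type $(k,0)$ (the \emph{first kind}) or $(t,r)$ (the \emph{second kind}). An \emph{edge} is a split subspace of type $(k,r)$. Thus the edge $e=S\oplus c$ contains the vertex $S$ and the vertices $T\oplus c$ with $T\le S$. We write $\partial e$ for the formal sum of these vertices, extend $\partial$ linearly, and identify sets with formal sums. A \emph{matching} is a set of edges no two of which share a vertex.

Let $\dim V_1=n$ and $\dim V_2=n-t$, and regard the $r$-subspaces $c$ of $V_2$ as colors. A perfect matching of all vertices of $V_1\oplus V_2$ gives each $k$-subspace of $V_1$ one color, so that each $t$-subspace lies in exactly one $k$-subspace of each color. This is the required large set.

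For a split space $D$ and a vector space $K$ put $D[K]=(D_1\oplus K)\oplus(D_2\oplus K)$. If $A\le D$ is split and $\psi\in\Hom(A,K)$, the \emph{lift} $A_\psi\le D[K]$ is the sum of the graphs of $\psi|_{A_1}$ and $\psi|_{A_2}$. The vertices of $e_\psi$ are the lifts $x_\psi$ of the vertices $x$ of $e$.

\paragraph{Nodes.}
Put $\ell=10k^2\cdot k!$ and $L=\F_{q^\ell}$. The \emph{rank} of an $L$-space is its dimension over $L$. A \emph{node} $\nu=(H,F,\pi)$ consists of a split space $H$ with $\dim H_1-\dim H_2=t$, an $L$-space $F$ of rank at most $k$, and a linear map $\pi\colon H\to F$ that maps both $H_1$ and $H_2$ onto $F$. We require that $d(\nu)=\dim(H_1\cap\ker\pi)$ is at least $k+t$ and congruent to $n$ modulo $\ell$.

A subspace of $H$ \emph{spans} if its image spans $F$ over $L$. Let $X(\nu)$ be the set of spanning vertices. An edge is \emph{regular} if all its $k$-subspaces, split or not, span. The node is \emph{full} if $F$ has rank $k$.

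Let $W$ be an $L$-space and $\rho\colon H\to W$ a linear map such that $\hat\pi=(\pi,\rho)$ maps $H_1$ and $H_2$ onto $F\oplus W$. To \emph{refine} $\nu$ by $\rho$ is to form, for each $L$-subspace $\hat F\le F\oplus W$ of rank at most $k$ that projects onto $F$, the \emph{child} $(\hat H,\hat F,\hat\pi)$ with $\hat H_i=H_i\cap\hat\pi^{-1}(\hat F)$. Each child has parameter $d(\nu)-\dim W$, and the vertex sets of the children partition $X(\nu)$.

We use two known results. The inclusion matrix of $t$-subspaces against $k$-subspaces of $\F_q^{k+t}$ is nonsingular \cite{Kan72}. If $h\ge k+t$ is admissible, there is a \emph{signed} $S_q(t,k,h)$, that is, an integer function on $k$-subspaces whose sum over those containing any given $t$-subspace is $1$ \cite{RS89}.

\begin{lem}\label{lem:signed}
(a) There is a positive integer $M\le q^{O(1)}$ with the following property. For a $t$-subspace $T$ of a $(k+t)$-space there is an integer function $\Delta(S)$ on $k$-subspaces, depending only on $\dim(S\cap T)$ and bounded by $q^{O(1)}$, such that $\sum_{S\ge T'}\Delta(S)$ is $M$ for $T'=T$ and $0$ for all other $t$-subspaces $T'$.

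(b) If $\nu$ is a node with $\dim H=O(1)$, then $X(\nu)=\partial\Phi$ for an integer combination $\Phi$ of edges of $H$ with $\|\Phi\|_1\le q^{O(1)}$.
\end{lem}

\begin{proof}
(a) For $M=1$ there is a unique rational solution. It is invariant under the stabilizer of $T$, so it solves a nonsingular integer system of order $t+1$ with entries $q^{O(1)}$. Apply Cramer's rule.

(b) By M\"obius inversion over the $L$-subspaces of $F$, it suffices to treat the set of all vertices of a split space of type $(h,h-t)$, where $k+t\le h=O(1)$ and $h\equiv n\pmod\ell$. By Lemma~\ref{lem:div} there is a signed $S_q(t,k,h)$. Reducing it modulo $M$ and correcting the error with (a), we get one, say $z$, with values bounded by $q^{O(1)}$. There are $N=\qbinom{h-t}{r}$ colors. Use $z$ in all colors but one, and $1-(N-1)z$ in the last.
\end{proof}

\begin{lem}\label{lem:span}
Let $F$ have rank at most $k$, let $\dim y=k$, and let $y\to F$ be a linear map whose image spans $F$. Extend it uniformly at random to $y\oplus\F_q^a$, where $a\le2k$. With probability at least $1-q^{-5k^2}$, the image of every $k$-subspace spans $F$.
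\end{lem}

\begin{proof}
If a $k$-subspace meets $y$ in dimension $k-j$, the image of the intersection spans an $L$-subspace of corank at most $j$. The other $j$ basis vectors have independent uniform images, and they complete the span with probability at least $1-2/|L|$. There are at most $q^{3k^2}$ subspaces to consider.
\end{proof}

The plan is to refine the \emph{root} $(V_1\oplus V_2,0,0)$ repeatedly. Full nodes are matched algebraically, except for a small part. The remaining vertices form bounded \emph{holes}, each of which has a signed solution by Lemma~\ref{lem:signed}. Each hole is then filled by a local change of the matching.

\section{Labels from Rank-Metric Codes}\label{sec:codes}

Let $\dim K\ge\dim D$, regard $K$ as a field, and embed $D$ in it. The maps $v\mapsto\sum_{i<j}a_iv^{q^i}$ with $a_i\in K$ form the \emph{Gabidulin code of strength} $j$ \cite{Del78,Gab85}. It restricts bijectively onto $\Hom(y,K)$ for every $j$-subspace $y$. Among the codewords vanishing on a given $(j-1)$-subspace, the top coefficient $a_{j-1}$ takes every value once. The strength is $k$ unless stated otherwise.

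In this section $k\le\dim D=O(1)$, and $X$ is a set of $k$-subspaces of $D$. A subspace $C\le\Hom(D,K)$ is an \emph{interpolating code} if restriction maps it bijectively onto $\Hom(x,K)$ for each $x\in X$, and onto $\Hom(R,K)$ for each $(k-1)$-subspace $R$ of $D$. Let $C_R$ be the set of codewords vanishing on $R$, so that $|C_R|=|K|$. For a map $\psi$ defined on $x$, let $I_x\psi$ be the codeword that agrees with $\psi$ on $x$. Gabidulin codes and direct sums of interpolating codes are interpolating.

A function $f\colon X\to\F_q$ is \emph{cheap} if
\[
f(x)=\beta(I_x\psi)\qquad(x\in X)
\]
for an interpolating code $C$ with $\dim K=O(1)$, a map $\psi\in\Hom(D,K)$ and a linear form $\beta$ on $C$. Vectors, forms and matrices depending on $x$ are cheap if their coordinates are. Closure properties are applied only $O(1)$ times.

\begin{lem}\label{lem:ring}
Constants are cheap. Sums and products of cheap functions are cheap. If $f$ is cheap and nowhere zero, then $1/f$ is cheap.
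\end{lem}

\begin{proof}
For constants take $\psi\in C$, and for sums take direct sums. Let $f_i$ be given by $(C_i,\psi_i,\beta_i)$. The code
\[
\{(\gamma_1,\ \gamma_2-\beta_1(\gamma_1)\psi_2):\gamma_i\in C_i\}
\]
is interpolating. Its codeword that agrees with $(\psi_1,0)$ on $x$ has $\gamma_1=I_x\psi_1$ and $\gamma_2=f_1(x)I_x\psi_2$. So $\beta_2(\gamma_2)=f_1(x)f_2(x)$.

Now let $f$ be nowhere zero. Add a Gabidulin summand on which $\psi$ is zero and $\beta$ is a nonzero linear form in the top coefficient. Then $\beta$ is nonzero on every $C_R$, so $\ker\beta$ restricts onto $\Hom(R,K)$. On $x$, the map $\psi$ agrees with a codeword outside $\ker\beta$. Hence $C'=\ker\beta\oplus\langle\psi\rangle$ is interpolating. Choose $\gamma\in C$ with $\beta(\gamma)=1$. In the element of $C'$ that agrees with $\gamma$ on $x$, the coefficient of $\psi$ is $1/f(x)$.
\end{proof}

For $j\ge b$ let $N_j(z_1,\dots,z_b)$ be the norm of $z_1+\vartheta z_2+\dots+\vartheta^{b-1}z_b$, where $\F_{q^j}=\F_q(\vartheta)$. This form of degree $j$ has no nontrivial zero over $\F_q$, and $N_j(z_1,0,\dots,0)=z_1^j$. The next proof follows the cancellation argument for rings of stable range one \cite{Bas64}.

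\begin{lem}\label{lem:basis}
(a) A cheap matrix of size $O(1)$ that has full row rank at every $x$ has a cheap right inverse, and its kernel has a cheap basis.

(b) Let $y(x)\le D$ have constant dimension $j\ge1$, and let its annihilator be spanned by $O(1)$ cheap forms. Then $y(x)$ has a cheap basis. This applies to $y(x)=x$.
\end{lem}

\begin{proof}
(a) Write $N_{b+1}-z_1N_b=\sum_{i\ge2}z_ih_i$ with polynomials $h_i$. If $f=(f_1,\dots,f_b)$ is the first row, then
\[
f_1+\sum_{i\ge2}f_i\,\frac{h_i(f)}{N_b(f)}=\frac{N_{b+1}(f)}{N_b(f)}
\]
is nowhere zero. So cheap invertible column operations turn this row into $(1,0,\dots,0)$. Repeating this with the other rows turns the matrix into $(I\mid0)$.

(b) For $a\ge\dim D$ let $G_a\le\Hom(D,\F_q^a)$ be a Gabidulin code of strength $j$. Every element of $\Hom(D,\F_q^a)$ is the sum of a unique codeword and a map whose coordinates are combinations of the given forms. By (a), this codeword, the interpolation on $y(x)$, is given by a cheap matrix.

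Take $a=\dim D$. Deleting the last coordinate and interpolating on $y(x)$ is a cheap surjection $G_{a+1}\to G_a$. Its kernel is mapped isomorphically onto the dual of $y(x)$ by the last coordinate. So (a) gives cheap forms $\eta_1,\dots,\eta_j$ that restrict to a basis of this dual. The dual basis of $y(x)$ solves a cheap linear system of full column rank, so it is cheap by the transpose of (a).

Finally, use a Gabidulin code and let $\psi$ run through a basis of $\Hom(D,K)$. The coordinates of the maps $\psi-I_x\psi$ are cheap forms that span the annihilator of $x$.
\end{proof}

For a Gabidulin code the matrix of $I_x$ is cheap, and it determines $x$ through its kernel. Hence for every field $\E\supseteq\F_q$ of sufficiently large bounded degree there is a cheap injection
\begin{equation}\label{eq:phi}
\varphi\colon X\to\E .
\end{equation}

\begin{lem}\label{lem:label}
Let $\mathcal F$ be spanned by $O(1)$ cheap functions, and let $\dim Y=O(1)$. There are an interpolating code $C$ with $\dim D\le\dim K=O(1)$ and a linear map $\lab\colon C\to Y$ with the following properties, where the \emph{label} of $u\in\Hom(x,K)$ is $\lab(I_xu)$.
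\begin{enumerate}
\item[(a)] $\lab(C_R)=Y$ for every $(k-1)$-subspace $R$.
\item[(b)] For each $f\colon X\to Y$ with coordinates in $\mathcal F$ there is a set $\Gamma(f)\subseteq\Hom(D,K)$ that restricts, for every $x\in X$, bijectively onto the maps with label $f(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a direct sum with one summand for each pair of a spanning function and a coordinate of $Y$, and let its form $\beta$ contribute to that coordinate of $\lab$. Add a Gabidulin summand whose top coefficient is mapped onto $Y$, which gives (a). By linearity there is $\psi$ with $\lab(I_x\psi)=f(x)$ for all $x$. Take $\Gamma(f)=\psi+\ker\lab$.
\end{proof}

If the vertices of an edge $e$ belong to $X$, then the lifts $e_\psi$ with $\psi\in\Gamma(f)$ form a matching. Over each vertex $x$ of $e$ it covers exactly the lifts with label $f(x)$. We refer to this matching as \emph{$e$ with label $f$}.

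\section{Three Local Constructions}\label{sec:local}

Let $d_0$ be the least integer with $d_0\ge k+t$ and $d_0\equiv n\pmod\ell$. The \emph{standard node} is the full node with $D_1=\F_q^{d_0}\oplus L^k$, $D_2=\F_q^{d_0-t}\oplus L^k$ and the natural map $\pi$ onto $L^k$.

\begin{lem}[Tile]\label{lem:tile}
Let $X$ be the vertex set of the standard node $D$. All vertices of $X$ lie in the same number of regular edges. There are $C_*\le\Hom(D,K_*)$ and $\lab\colon C_*\to Y$ as in Lemma~\ref{lem:label}, and a set $\tau\subseteq Y$ with $|\tau|\ge(1-q^{-1/2})|Y|$, such that the lifts of vertices of $X$ with label in $\tau$ have a perfect matching.
\end{lem}

\begin{proof}
Consider the automorphisms of $D_1$ and $D_2$ that fix the kernels of $\pi$ pointwise and induce the same element of $\GL(k,L)$. They preserve regularity and are transitive on each kind of vertex in $X$. The numbers of vertices of the first and second kind are
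\[
\frac{|\GL(k,L)|\,q^{d_0k}}{|\GL(k,q)|}\qquad\text{and}\qquad
\frac{|\GL(k,L)|\,q^{d_0k-tr}}{|\GL(t,q)|\,|\GL(r,q)|}.
\]
Their ratio is $1:\qbinom{k}{t}$, as in an edge. So all degrees are equal.

Take a cheap basis of $x\in X$. Let $f_1$ be a norm form in the $k\times k$ minors of its $D_1$-components, and $f_2$ a norm form in the coordinates of its $D_2$-components. Then $f_i(x)\ne0$ exactly for vertices of the $i$th kind. So the indicator $\varepsilon=f_1/(f_1+f_2)$ of the first kind is cheap.

For $x=T\oplus c$, the annihilator of $T$ is the sum of those of $x$ and $D_1$, and similarly for $c$. On vertices of the first kind we use $\varepsilon$ to substitute a fixed $T$ and $c$. Lemma~\ref{lem:basis} now gives cheap bases $v_1,\dots,v_t$ of $T$ and $v_{t+1},\dots,v_k$ of $c$. The vectors $\pi v_i$ are an $L$-basis of $L^k$.

Fix a basis $1=\xi_1,\dots,\xi_\ell$ of $L$. Let $b(x)$ be the list consisting of the standard basis of $\F_q^{d_0}$ and the vectors $\xi_a\pi v_i\in D_1$, omitting those with $a=1$ and $i\le t$. It is a cheap basis of a complement of $T$ in $D_1$. Put $j=\dim D_1-k$, and let $Y$ be the space of $j\times(j+r)$ matrices. Evaluation on $b(x)$ identifies $Y$ with the $j$-tuples $\eta$ of linear forms on $D_1$ that vanish on $T$.

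Let $\tau$ consist of the matrices for which $\eta$ is independent and $\ker\eta\oplus c$ is a regular edge. This set does not depend on $x$, since in the chosen bases $\pi$ has the same $L$-coordinates for all $x$. A random $\eta$ is independent with probability at least $1-1/q$, and then $\ker\eta$ is a uniform $k$-subspace through $T$. By Lemma~\ref{lem:span}, $\tau$ has density at least $1-5/(4q)\ge1-q^{-1/2}$.

Consider all pairs $(e,\eta)$, where $e=S\oplus c$ is regular and $\eta$ is an ordered basis of the annihilator of $S$ in the dual of $D_1$. At a vertex $x$ of the second kind, the pairs with $x\le e$ correspond bijectively to $\tau$ by $\eta\mapsto\eta(b(x))$. At a vertex of the first kind there are also $|\tau|$ pairs, and we give them distinct values $y_{e,\eta}\in\tau$. Put
\[
f_{e,\eta}(x)=(1-\varepsilon(x))\,\eta(b(x))+\varepsilon(x)\,y_{e,\eta}.
\]
The coordinates of all these functions lie in the span of $\varepsilon$ and the coordinates of $(1-\varepsilon)b$. Apply Lemma~\ref{lem:label}, and take $e$ with label $f_{e,\eta}$ for every pair.
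\end{proof}

\begin{lem}[Absorber]\label{lem:absorber}
Let $H$ be a split space of dimension $O(1)$. Let $J$ be a set of its vertices with $J=\partial\Phi$, where $\Phi$ is integral and $\|\Phi\|_1\le q^{O(1)}$. There are a space $K$ of dimension $O(1)$ and matchings $P^+,P^-$ in $H[K]$ such that $\partial P^+=J+\partial P^-$ and $\dim(e\cap H)\le k-1$ for all $e\in P^-$.
\end{lem}

\begin{proof}
Let $K=\E^4$ for a field $\E$ of large bounded degree. Any four of the subspaces $\E\cdot(1,z,z^2,z^3)$ are independent. We use a new one of them for each of the $q^{O(1)}$ operations below. For a lift $e_\psi$ we have $e_\psi\cap H\le\ker(\psi|_e)$. We call the latter space the \emph{kernel} of the lift.

Write $\Phi=\sum_i\pm e_i$. For each $i$ take a Gabidulin code $C$ with values in a new subspace $K_i$, and put $\psi^*(v)=v^{q^k}$. Replace $e=e_i$ by
\[
\sum_{\gamma\in C}e_{\gamma+\psi^*}-\sum_{\gamma\in C\setminus\{0\}}e_\gamma ,
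\]
which has the same boundary. Each new vertex is covered once with each sign. All kernels have dimension at most $k$. Each $k$-subspace of $e_i$ is the kernel of exactly one new edge, and that edge has the sign of $e_i$.

It remains to remove the negative edges whose kernel is a $k$-subspace $x_0$. Apply \eqref{eq:phi} and Lemma~\ref{lem:label} to the set of all $k$-subspaces of $H$, with $Y=\E_1^2$ for a suitable field $\E_1$. Put $\omega(x)=\varphi(x)-\varphi(x_0)$ and
\[
\Gamma^+=\bigcup_{s\in\E_1^*}\Gamma\big((s\omega,\ s^{-1})\big),\qquad
\Gamma^-=\bigcup_{s\in\E_1^*}\Gamma\big((s,\ s^{-1}\omega)\big).
\]
Both sets restrict injectively to every $k$-subspace $x$. For $x\ne x_0$ the two images are equal, since both consist of the maps with labels on the hyperbola $y_1y_2=\omega(x)$. For $x=x_0$ they are disjoint. Translate both sets by the same map, so that $0\in\Gamma^+$. Then no other element of $\Gamma^+\cup\Gamma^-$ vanishes on $x_0$.

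If $x_0$ is a vertex, the signed number of edges with kernel $x_0$ is $1$ for $x_0\in J$ and $0$ otherwise. Group each negative one with its own positive one. If $x_0$ is not a vertex, each negative edge with kernel $x_0$ forms a group by itself. For each group let $\Gamma^\pm$ take values in a new subspace, and replace each edge $e_\psi$ of the group by
\[
\sum_{\gamma\in\Gamma^-}e_{\psi+\gamma}-\sum_{\gamma\in\Gamma^+\setminus\{0\}}e_{\psi+\gamma}.
\]
Over vertices $x\ne x_0$ the boundary is unchanged, and over $x_0$ the changes within a pair cancel. The new kernels are proper subspaces of $x_0$.

A new vertex over $x\ne x_0$ has nonzero components in $K_i$ and in the subspace of the group, and these identify the replaced edge. A new vertex over $x_0$ identifies the group. In both cases it is covered exactly once with each sign. The vertices of $H$ are now covered only by the unpaired positive edges. So the positive and the negative edges form the required matchings.
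\end{proof}

The last construction turns an identity between multisets of edges into a perfect matching.

\begin{lem}[Insertion]\label{lem:insert}
Let $\PP$ be a matching with vertex set $X$ in a split space $D$ of any dimension. Let $\Theta$ be a multiset of at most $q^{O(1)}$ edges with $\partial\Theta=\sum_{b\in\PP}m_b\,\partial b$, where all $m_b\ge1$. Let $e\in\Theta$. There is a space $K$ with $2k\le\dim K=O(1)$ such that the set of all lifts of $X$ in $D[K]$ has a perfect matching that contains $e$ and consists of lifts of edges of $\PP\cup\Theta$.
\end{lem}

\begin{proof}
Since $|X|\le q^{O(1)}$, a random linear map from $D$ to a space of large bounded dimension is injective on all sums $x+x'$ with $x,x'\in X$ with positive probability. Composing with such a map, we may use Section~\ref{sec:codes} for $X$. Take $\varphi\colon X\to\E$ as in \eqref{eq:phi} with $|\E|\ge|\Theta|$. Apply Lemma~\ref{lem:label} with $Y=\E^3\oplus\E^2$ and with $\mathcal F$ spanned by $1$ and the coordinates of $\varphi$.

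Index the members $e_i$ of $\Theta$ by distinct $i\in\E$, and put $v_i(x)=(1,i,\varphi(x))\in\E^3$. Distinct pairs $(i,x)$ give nonproportional vectors. Take $e_i$ with label $sv_i$, for all $i$ and all $s\in\E^*$. This covers the labels $\E^*v_i(x)$ over each vertex $x$ of $e_i$.

We cover the remaining labels separately over each $b\in\PP$. Fix $m_b$ pairwise nonproportional vectors $w\in\E^2$. For each vertex $x_0$ of $b$, match them with the $m_b$ indices $i$ for which $x_0\le e_i$. Consider a resulting triple $(x_0,i,w)$, and put $v=v_i(x_0)$ and $\omega(x)=\varphi(x)-\varphi(x_0)$. Take $b$ with each of the labels
\[
sv+(a+s^{-1}\omega)\,w\quad(s,a\in\E^*),\qquad\qquad s\omega\,v+s^{-1}w\quad(s\in\E^*).
\]
Over $x\ne x_0$ these cover the set $Z=\E^*v+\E w$ exactly once. Over $x_0$ they cover $(Z\setminus\E^*v)\cup\E^*w$ exactly once.

The sets $Z$ of different triples are disjoint from each other and from all the sets $\E^*w$. Over each vertex of $b$, the omitted sets $\E^*v$ are those covered by $\Theta$, and each set $\E^*w$ is covered by exactly one triple. So over every vertex of $b$ the union of all sets $Z$ and $\E^*w$ is covered exactly once. For each $y$ outside this union, take $b$ with constant label $y$.

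The resulting perfect matching contains some lift $e_\psi$ with $\psi\in\Hom(D,K)$. Translate it by $-\psi$.
\end{proof}

\section{The Existence of Large Sets of $q$-Steiner Systems}\label{sec:existence}

Let $D$, $X$, $C_*$, $K_*$ and $\tau$ be as in Lemma~\ref{lem:tile}. Put
\[
g=\dim D,\qquad \kappa=\dim K_*,\qquad \delta=\frac1{8\kappa},\qquad m=\ell\lceil n^{2/3}\rceil,\qquad W=L^{m/\ell}.
\]
Fix subspaces $V_i^\flat\le V_i$ of dimension $2m+g\lfloor n/(2g)\rfloor$, and a linear map $\pi\colon V_1\oplus V_2\to W$ that maps each $V_i^\flat$ onto $W$.

Let $\bigwedge W$ be the exterior algebra over $L$. For each $L$-subspace $F\le W$ of rank at most $k$, fix a nonzero element $p_F$ of the top exterior power of $F$. A linear map $\theta\colon(V_1\oplus V_2)\otimes_{\F_q}\bigwedge W\to W$ defines maps
\[
\rho_F(v)=\theta(v\otimes p_F).
\]
A map into $W$ is \emph{free} on a subspace if it sends a basis of that subspace to $L$-independent vectors.

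\begin{lem}\label{lem:theta}
For any $h=O(1)$ there is a map $\theta$ with the following properties.
\begin{enumerate}
\item[(a)] Every $\rho_F$ maps $V_i^\flat\cap\ker\pi$ onto $W$, for $i=1,2$.
\item[(b)] If $H\le V_1\oplus V_2$ has dimension at most $h$ and $F_0\le W$ has rank less than $k$, then $\rho_{F_0+Lw}$ is free on $H$ for all but a fraction $q^{-m/3}$ of the vectors $w\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\theta$ uniformly. For each of the $q^{O(m)}$ spaces $F$, part (a) fails with probability $q^{-\Omega(n)}$.

For (b), fix $F_0$, a basis $(v_i)$ of $H$ and a nonzero tuple $(\lambda_i)$ in $L$. The map $p\mapsto\sum_i\lambda_i\theta(v_i\otimes p)$ is a uniform linear map. The space $p_{F_0}\wedge W$ has dimension $m-O(1)$, so its image has dimension at least $m/2$, except with probability $q^{-\Omega(m^2)}$. There are $q^{O(n)}$ choices and $n=o(m^2)$, so we may assume that this always holds. For $w\notin F_0$, the element $p_{F_0+Lw}$ is an $L$-multiple of $p_{F_0}\wedge w$. Summing over the multiples and the tuples, the fraction of bad $w$ is at most $q^{O(1)-m/2}$.
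\end{proof}

\paragraph{Algorithm A.}
The algorithm constructs a matching, the \emph{template}, and a partition of the uncovered vertices into \emph{holes}. It uses an integer $a=O(1)$ that is chosen in Lemma~\ref{lem:load}. Each hole comes with a split space of bounded dimension, and $h$ in Lemma~\ref{lem:theta} is a bound for these dimensions.
\begin{enumerate}
\item[\textbf{A1}.] [\emph{Two large steps}.] Refine the root by $\pi$. Refine the child belonging to $F\le W$ by $\rho_F$, for every $F$.
\item[\textbf{A2}.] [\emph{Small steps}.] While there is a leaf $\nu$ that is not full and has $d(\nu)\ge d_0+g+a\ell$, refine it by a map to $L^a$. Choose this map uniformly among those that satisfy the surjectivity condition, independently for each node.
\item[\textbf{A3}.] [\emph{Small leaves}.] For each leaf $\nu=(H,F,\cdot)$ that is not full, declare $X(\nu)$ a hole with space $H$.
\item[\textbf{A4}.] [\emph{Full leaves}.] Identify the space of a full leaf with $D[K]$, so that its vertices are the lifts of $X$. Write
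\[
K=K_*^s\oplus K_{\rm rem}\oplus K_{\rm sp},\qquad g\le\dim K_{\rm rem}<g+\kappa .
\]
At depth $2$, below $F$, arrange that the two copies of $K_{\rm sp}$ are the spaces $V_i^\flat\cap\ker\pi\cap\ker\rho_F$. At greater depth put $K_{\rm sp}=0$. Regard $K_{\rm sp}$ as a vector space over $L'=\F_{q^g}$, and let $C_{\rm sp}$ be a direct sum of Gabidulin codes with values in $L'$. With a Gabidulin code $C_{\rm rem}$, put $C=C_*^s\oplus C_{\rm rem}\oplus C_{\rm sp}$.

The sets $X_\gamma=\{x_\gamma:x\in X\}$, $\gamma\in C$, partition the vertices of the leaf. Call $\gamma$ \emph{bad} if none of its components $\gamma_1,\dots,\gamma_s\in C_*$ has its label in $\tau$. In that case declare $X_\gamma$ a hole with space $D_\gamma$.

Otherwise let $i$ be least with $\lab\gamma_i\in\tau$. The \emph{tile} of $\gamma$ consists of the codewords that agree with $\gamma$ outside component $i$ and have their $i$th label in $\tau$. For each tile, match the union of its sets $X_\gamma$ by the translate of the matching of Lemma~\ref{lem:tile}.
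\end{enumerate}

By Lemma~\ref{lem:signed}(b), every hole satisfies the hypothesis of Lemma~\ref{lem:absorber}. Adding an element of $C_{\rm sp}$ permutes the template edges of a leaf. By Lemmas~\ref{lem:label}(a) and~\ref{lem:tile},
\begin{equation}\label{eq:bad}
\text{in each coset of $C_R$, the fraction of bad codewords is at most }q^{-s/2}.
\end{equation}
At depth $2$ we have $s\ge n/(3\kappa)$, and at greater depth $s\ge\dim K/\kappa-O(1)$. So always $q^{-s/2}|K|\le q^{(1-\delta)n+O(1)}$.

\begin{lem}\label{lem:load}
For a suitable $a=O(1)$, Algorithm A has an outcome in which every split subspace $R$ of dimension $i\le k-1$ lies in the spaces of at most $q^{(k-i-\delta/2)n+O(1)}$ holes.
\end{lem}

\begin{proof}
It suffices to treat $i=k-1$. Indeed, a smaller $R$ lies in at most $(2q^n)^{k-1-i}$ split $(k-1)$-subspaces, and each hole space containing $R$ contains one of them.

Let $z_j$ be the maximum over $R$ of the number of nodes of depth $j$ that are not full and whose space contains $R$. Then $z_2\le q^{O(m)}$. Consider one such node refined in A2. It has at most $k|L|^{(a+k)(k-1)}$ children that are not full. A uniform map to $L^a$ puts $R$ into the space of a given one with probability at most $|L|^{(k-a)(k-1)}$, and it satisfies the surjectivity condition with probability at least $1/16$. So the expected number of these children that contain $R$ is at most $q^{c_1}$, where $c_1=O(1)$ does not depend on $a$. Their number never exceeds $q^{O(a)}$.

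By Chernoff's inequality and a union bound over the at most $q^{2kn}$ spaces $R$, the maps at depth $j$ can be chosen so that
\[
z_{j+1}\le6q^{c_1}z_j+nq^{O(a)}.
\]
There are at most $n/a$ small steps along any branch. Choose $a$ with $(c_1+4)/a<\delta/5$. Then $z_j\le q^{\delta n/4}$ for all $j$.

Hence $R$ lies in at most $q^{\delta n/4+O(m)}$ leaves. A leaf that is not full is a single hole. In a full leaf, the codewords $\gamma$ with $R\le D_\gamma$ form the empty set or a coset of $C_{\bar R}$, where $\bar R$ is the projection of $R$ to $D$. By \eqref{eq:bad}, at most $q^{(1-\delta)n+O(1)}$ of them are bad.
\end{proof}

Fix such an outcome. A \emph{certificate} for an edge $e$ is a multiset $\Theta\ni e$ of at most $q^{O(1)}$ edges whose boundary equals that of a multiset of template edges. We obtain certificates from two rules.

\paragraph{The first rule.}
Let $e=\bar e_\psi$ be a regular edge in a full leaf, where $\bar e$ is a regular edge of $D$. Let $A(e)$ be the affine span in $C$ of the codewords $I_x\psi$, where $x$ runs through the vertices of $\bar e$. The code $C$ is a direct sum of copies of three codes of bounded dimension. So the operators $I_x\colon\Hom(\bar e,K)\to C$ have an affine span $\mathcal A(\bar e)$ of dimension $O(1)$, and
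\[
A(e)=\{\Lambda\psi:\Lambda\in\mathcal A(\bar e)\}.
\]
Each $\Lambda$ sends the restriction of a codeword to that codeword.

\emph{If $A(e)$ contains no bad codeword, then $e$ has a certificate whose template edges belong to the tiles meeting $A(e)$.}

To see this, take for each $\gamma\in A(e)$ the lifts of all regular edges of $D$ by all codewords in the tile of $\gamma$. By the first claim of Lemma~\ref{lem:tile}, their boundary is a multiple of the boundary of the matching of that tile. The resulting multiset contains $\sum_{\gamma\in A(e)}\bar e_\gamma$. Replace this sum by $\sum_{\alpha\in A(e)-A(e)}\bar e_{\psi+\alpha}$, which has the same boundary and contains $e$.

\paragraph{The second rule.}
Let $e=S\oplus c$ be a regular edge in a node with space $H$ that is refined with the map $\hat\pi$. To \emph{expand} $e$, we make the following random choices.

First choose linear maps $\alpha_i\colon e\to H_i$ for $i=1,2$, uniformly subject to $\hat\pi\alpha_i=\hat\pi|_e$, $\alpha_1|_S=\mathrm{id}$ and $\alpha_2|_c=\mathrm{id}$. For each $k$-subspace $B\le e$, the $L$-span of $\hat\pi(B)$ defines a child $\nu_B$, because $e$ is regular. This child contains the vertices
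\[
y=\alpha_1B\qquad\text{and}\qquad y=\alpha_1T\oplus\alpha_2c'\quad(B=T\oplus c',\ \dim T=t).
\]
Next choose $k$ vectors in the first space of $\nu_B$, spanning $U_B$, and $r$ vectors in its second space, spanning $c_B$. Choose them uniformly subject to the condition that, for each of these $y$, all $k$-subspaces of $y\oplus U_B\oplus c_B$ span in $\nu_B$. By Lemma~\ref{lem:span} this condition has probability at least $1/2$, and it involves only images under $\hat\pi$.

The \emph{derived edges} are $\alpha_1B\oplus c_B$, $S'\oplus c_B$ and $S'\oplus\alpha_2c'$, where $B=T\oplus c'$ and $S'$ is a $k$-subspace of $\alpha_1T\oplus U_B$. They are regular in $\nu_B$. Here we assume that the new vectors are independent where needed; this is verified below.

\emph{If all derived edges have certificates, then so does $e$, with template edges taken from those certificates.}

To see this, let $\Theta_0$ be the sum of the edges $\alpha_1S''\oplus\alpha_2c''$ over all decompositions $e=S''\oplus c''$ with $\dim S''=k$. It contains $e$. Counting complements gives
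\begin{align*}
\partial\Theta_0&=\sum_B\Big(q^{kr}[\alpha_1B]+q^{r^2}\sum_{B=T\oplus c'}[\alpha_1T\oplus\alpha_2c']\Big)\\
&=\sum_B\Big(q^{kr}\partial(\alpha_1B\oplus c_B)+q^{r^2}\sum_{B=T\oplus c'}\big([\alpha_1T\oplus\alpha_2c']-[\alpha_1T\oplus c_B]\big)\Big),
\end{align*}
since each $T$ has $q^{tr}$ complements in $B$. By Lemma~\ref{lem:signed}(a), applied in $\alpha_1T\oplus U_B$, the last difference multiplied by $M$ is the boundary of $\sum_{S'}\Delta(S')(S'\oplus\alpha_2c'-S'\oplus c_B)$. So $M\partial\Theta_0$ is the boundary of an integer combination of derived edges, of norm $q^{O(1)}$. Move the negative terms to the left. Then add to both sides the edges that complete each positive term to its certificate. The left side is now a certificate for $e$.

\paragraph{Algorithm B.}
The algorithm tries to fill one hole $J$ with space $H$. It either fails or changes the template on a set of $q^{O(1)}$ edges, which we say it \emph{uses}.
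\begin{enumerate}
\item[\textbf{B1}.] [\emph{Embed}.] Take $P^\pm$ in $H[K_0]$ from Lemma~\ref{lem:absorber}. Map $H[K_0]$ into $V_1\oplus V_2$ by the identity on $H$ and by independent uniform linear maps from the two copies of $K_0$ to $V_1$ and $V_2$.
\item[\textbf{B2}.] [\emph{Expand}.] Expand each $e\in P^-$ at the root. Expand each derived edge $e'$ at its node of depth $1$. Call the edges $e''$ derived in this second round the \emph{final edges} of $e$. Fail if one of their nodes is not full, or if final edges of two different members of $P^-$ lie in the same node.
\item[\textbf{B3}.] [\emph{Certify}.] Fail if some $A(e'')$ contains a bad codeword. Otherwise the two rules give a certificate for each $e\in P^-$. Let $\PP_e$ be its set of template edges, and let $K'$ be the space given by Lemma~\ref{lem:insert}.
\item[\textbf{B4}.] [\emph{Insert}.] For each $e\in P^-$ let $G$ be the $L$-span of $\pi(e)$, and put
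\[
K_i^\sharp=\{v\in V_i^\flat\cap\ker\pi:\ \theta(v\otimes\textstyle\bigwedge G)=0\}.
\]
Choose uniform linear maps $j_i\colon K'\to K_i^\sharp$. Every leaf $\nu$ containing an edge of $\PP_e$ lies below some $F\le G$, so $K_i^\sharp$ lies in the $i$th copy of its space $K_{\rm sp}$. Let $K_\nu\le K_{\rm sp}$ be the $L'$-span of $j_1K'+j_2K'$. The \emph{region} of $b\in\PP_e$ is the set of template edges obtained from $b$ by adding a codeword of $C_{\rm sp}$ with values in $K_\nu$. Fail if two regions meet, or if some $j_i$ does not send a basis to $L'$-independent vectors in one of these leaves. Otherwise replace the union of the regions by a matching of the same vertices that contains $e$.
\item[\textbf{B5}.] [\emph{Absorb}.] Replace $P^-$ by $P^+$.
\end{enumerate}

The matching required in B4 exists. The region of $b$ covers all vertices obtained from the vertices $x$ of $b$ by adding elements of $\Hom(x,K_\nu)$. Choose complements of $j_1K'$ and $j_2K'$ in $K_\nu$, and identify both with one space $K''$. Then $\dim K''\ge\dim K'\ge\dim b$, and the covered vertices are all lifts of the vertices of $b$ in $b[K'\oplus K'']$. The direct sum of Gabidulin codes for $K'$ and $K''$ matches these lifts, and it matches those in $b[K']$ among themselves. We keep the other edges. The lifts in the spaces $b[K']$, for all $b\in\PP_e$ together, are matched by Lemma~\ref{lem:insert}.

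After B5 the same vertices as before are covered, together with $J$.

For the analysis we regard each vector chosen in B1 or B2 as the image of a new formal generator. In an expansion these vectors are the values of $\alpha_1$ on a basis of $c$, the values of $\alpha_2$ on a basis of $S$, and the vectors spanning the $U_B$ and $c_B$. All edges in B1 and B2 are then images of fixed subspaces of a formal split space containing $H$. The algorithm also fails if this map is not injective on $H[K_0]$ together with the $O(1)$ generators leading to some final edge.

\begin{lem}\label{lem:B}
For every hole, Algorithm B succeeds with probability at least $1/2$. For every template edge, the sum over all holes of the probability that Algorithm B succeeds and uses this edge is at most $q^{-\delta n/3}$.
\end{lem}

\begin{proof}
Each generator is uniform in a coset of a subspace of dimension $n-O(m)$, given the earlier ones. So injectivity fails with probability $q^{-\Omega(n)}$.

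\emph{Step B2.} For $e\in P^-$ and a $k$-subspace $B\le e$, let $\Sigma(e,B)$ be the formal space spanned by $H[K_0]$, the generators for $\alpha_1$ and $\alpha_2$, and those for $U_B$ and $c_B$. Let $F$ be the $L$-span of $\pi(B)$. Since $\dim(e\cap H)\le k-1$, the space $B$ has a hyperplane $B_0\ge B\cap H$. The image $w$ of a vector of $B\setminus B_0$ is uniform in $W$, given $\pi|_{B_0}$. So $F=F_0+Lw$ as in Lemma~\ref{lem:theta}(b), and $\rho_F$ is free on $H$ with probability $1-q^{-\Omega(m)}$.

Given all images under $\pi$, the generators of B1 and of the first round have independent uniform images under $\rho_F$, by Lemma~\ref{lem:theta}(a). Hence, with probability $1-q^{-\Omega(m)}$, the map $\rho_F$ is free on $\Sigma(e,B)+\Sigma(e_1,B_1)$ for all $q^{O(1)}$ choices of $(e,B)$ and $(e_1,B_1)$. Assume this. Then the nodes of all final edges are full.

Suppose that final edges of $e\ne e_1$ lie in the same node. This node comes from $k$-subspaces $B'\le e'$ and $B_1'\le e_1'$ of derived edges, whose images under $\rho_F$ have the same $L$-span. By freeness, $B'=B_1'$ as formal subspaces. So $B'$ lies in $\Sigma(e,B)\cap\Sigma(e_1,B_1)=H[K_0]$. By construction $e'\cap H[K_0]\le y\cap e$ for one of the vertices $y$ in the expansion of $e$. So $B'=y$ is a vertex of $e$, and in the same way of $e_1$. This is impossible, because $P^-$ is a matching.

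\emph{Step B3.} Fix a formal final edge $e''$ of $e$, and put $R=e''\cap H\le e\cap H$. This is a fixed split subspace of dimension $i\le k-1$. Condition on $F$ and on the images under $(\pi,\rho_F)$ of the generators leading to $e''$. These generators are then independent and uniform in cosets of $V_1\cap\ker(\pi,\rho_F)$ or $V_2\cap\ker(\pi,\rho_F)$. The same holds for a split basis of a complement of $R$ in $e''$. This has two consequences.

First, $e''$ equals a given edge with probability at most
\begin{equation}\label{eq:point}
q^{-(k+r-i)n+O(m)},
\end{equation}
and only if that edge contains $R$.

Second, write $e''=\bar e_\psi$ in its leaf and condition also on the projection to $D$. The distribution of $\psi$ is invariant under adding codewords that vanish on the projection of $R$. So is the distribution of $\Lambda\psi$, for each $\Lambda\in\mathcal A(\bar e)$. By \eqref{eq:bad}, $A(e'')$ contains a bad codeword with probability at most $q^{O(1)-s/2}=q^{-\Omega(n)}$.

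\emph{Step B4.} Since $G$ has rank at most $k+r$, the space $K_i^\sharp$ has codimension $O(m)$ in $K_{\rm sp}$. So, given the earlier steps,
\begin{equation}\label{eq:dom}
\begin{minipage}{0.82\textwidth}
the distribution of $(j_1,j_2)$ is at most $q^{O(m)}$ times the uniform distribution on $\Hom(K',K_{\rm sp})^2$.
\end{minipage}
\end{equation}
Regions of distinct edges of $\PP_e$ meet only if the two edges lie in one leaf and a fixed nonzero vector lies in $K_\nu$. By \eqref{eq:dom}, this and the failure of $L'$-independence have probability $q^{-\Omega(n)}$. Regions for different $e$ lie in different leaves. The total failure probability is therefore $q^{-\Omega(m)}\le1/2$.

\emph{Usage.} All expectations are now summed over the holes. By Lemma~\ref{lem:load} and \eqref{eq:point}, a given edge occurs as a final edge with expected multiplicity at most
\[
q^{O(1)}\max_{i\le k-1}q^{(k-i-\delta/2)n}\,q^{-(k+r-i)n+O(m)}=q^{-rn-\delta n/2+O(m)}.
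\]
Fix a codeword $\gamma$ of a full leaf of depth $2$. Each operator $\Lambda$ is surjective, so $\Lambda\psi=\gamma$ has $|K|^r\le q^{rn}$ solutions $\psi\in\Hom(\bar e,K)$. There are $q^{O(1)}$ pairs $(\bar e,\Lambda)$. So the expected number of final edges with $\gamma\in A(e'')$ is at most $q^{-\delta n/2+O(m)}$. Tiles have size $q^{O(1)}$, so the same bound holds for the expected number of sets $\PP_e$ that contain a given template edge.

Finally, a template edge $b'$ is used only if $b'=b+\gamma$, where $b\in\PP_e$ and $\gamma\in C_{\rm sp}$ has its values in $K_\nu$. By \eqref{eq:dom}, the conditional probability of the last event is at most $q^{O(m)}p(\gamma)$. Here $p(\gamma)$ is its probability for uniform maps, and $\sum_\gamma p(\gamma)\le q^{O(1)}$ because $\dim K_\nu=O(1)$. So $b'$ is used with total probability at most $q^{-\delta n/2+O(m)}\le q^{-\delta n/3}$.
\end{proof}

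\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to show that (ii) implies (i). Run Algorithm B independently for all holes, each run starting from the original template and conditioned on success. For each pair of holes consider the event that their runs use a common template edge.

A run uses $q^{O(1)}$ edges. By Lemma~\ref{lem:B}, the events involving a fixed hole have total probability at most $q^{O(1)-\delta n/3}\le1/8$. Each event is mutually independent of those that involve neither of its two holes, and the other events have total probability at most $1/4$. By the asymmetric Lov\'asz local lemma \cite[Chapter~19]{MR02}, there is an outcome in which none of the events occurs.

The changes to the template can then be made simultaneously. They give a perfect matching of all vertices of $V_1\oplus V_2$, which is a large set. All constants depend only on $k$, and all estimates hold for every $q\ge2$ once $n$ is large in terms of $k$.
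\end{proof}

\section{Further Results}\label{sec:further}

Unions of disjoint $q$-Steiner systems are designs. Orthogonal complements carry a large set with block dimension $k$ to one with block dimension $n-k$ \cite[Section~4]{BKOW14}. This gives all possible numbers of classes in the admissible dimensions.

\begin{cor}
Let $n\ge n_0(k)$ be admissible. For every prime power $q$ and every divisor $N$ of $\qbinom{n-t}{k-t}$, there are large sets $LS_q[N](t,k,n)$ and $LS_q[N](t,n-k,n)$.
\end{cor}

Condition (iii) is particularly simple for $t=1$ and for $t=k-1$.

\begin{cor}
Let $n\ge n_0(k)$, and let $q$ be any prime power.
\begin{enumerate}
\item[(a)] $\PG(n-1,q)$ has a $(k-1)$-parallelism if and only if $k$ divides $n$.
\item[(b)] A large set of systems $S_q(k-1,k,n)$ exists if and only if $n-k+1$ is coprime to $k!$. For $k=3$ this means $n\equiv1,3\pmod6$.
\end{enumerate}
\end{cor}

Join two $k$-subspaces if they meet in dimension at least $t$. The $k$-subspaces through a fixed $t$-subspace form a clique of size $\qbinom{n-t}{k-t}$ in this power of the Grassmann graph. A proper coloring with that many colors is the same as a large set of $q$-Steiner systems. So for $n\ge n_0(k)$, the chromatic number equals $\qbinom{n-t}{k-t}$ exactly when (iii) holds.

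The threshold given by the proof is very large, and the theorem says nothing about small cases such as $S_q(2,3,7)$. It also does not cover large sets of index $\lambda>1$ in dimensions that are not admissible for $q$-Steiner systems.

\begin{thebibliography}{99}

\bibitem{Bak76} R.~D.~Baker. Partitioning the planes of $AG_{2m}(2)$ into $2$-designs. \emph{Discrete Mathematics}, 15:205--211, 1976.

\bibitem{Bas64} H.~Bass. $K$-theory and stable algebra. \emph{Publications Math\'ematiques de l'IH\'ES}, 22:5--60, 1964.

\bibitem{Beu74} A.~Beutelspacher. On parallelisms in finite projective spaces. \emph{Geometriae Dedicata}, 3:35--40, 1974.

\bibitem{BEO16} M.~Braun, T.~Etzion, P.~R.~J.~\"Osterg\aa rd, A.~Vardy, and A.~Wassermann. Existence of $q$-analogs of Steiner systems. \emph{Forum of Mathematics, Pi}, 4:e7, 2016.

\bibitem{BKKL17} M.~Braun, M.~Kiermaier, A.~Kohnert, and R.~Laue. Large sets of subspace designs. arXiv:1411.7181.

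\bibitem{BKOW14} M.~Braun, A.~Kohnert, P.~R.~J.~\"Osterg\aa rd, and A.~Wassermann. Large sets of $t$-designs over finite fields. arXiv:1305.1455.

\bibitem{Cam74} P.~J.~Cameron. Locally symmetric designs. \emph{Geometriae Dedicata}, 3:65--76, 1974.

\bibitem{Del76} P.~Delsarte. Association schemes and $t$-designs in regular semilattices. \emph{Journal of Combinatorial Theory, Series A}, 20:230--243, 1976.

\bibitem{Del78} P.~Delsarte. Bilinear forms over a finite field, with applications to coding theory. \emph{Journal of Combinatorial Theory, Series A}, 25:226--241, 1978.

\bibitem{STS} \emph{Existence of $q$-analogs of Steiner triple systems}. Preprint, arXiv:2612.48301.

\bibitem{FLV14} A.~Fazeli, S.~Lovett, and A.~Vardy. Nontrivial $t$-designs over finite fields exist for all $t$. arXiv:1306.2088.

\bibitem{Gab85} E.~M.~Gabidulin. Theory of codes with maximum rank distance. \emph{Problems of Information Transmission}, 21:1--12, 1985.

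\bibitem{Kan72} W.~M.~Kantor. On incidence matrices of finite projective and affine spaces. \emph{Mathematische Zeitschrift}, 124:315--318, 1972.

\bibitem{Kee14} P.~Keevash. The existence of designs. arXiv:1401.3665.

\bibitem{Kee18} P.~Keevash. The existence of designs II. arXiv:1802.05900.

\bibitem{KSS25} P.~Keevash, A.~Sah, and M.~Sawhney. The existence of subspace designs. \emph{Proceedings of the London Mathematical Society}, 2025. arXiv:2212.00870.

\bibitem{KLW18} M.~Kiermaier, R.~Laue, and A.~Wassermann. A new series of large sets of subspace designs over the binary field. arXiv:1603.06976.

\bibitem{LRV20} S.~Lovett, S.~Rao, and A.~Vardy. Probabilistic existence of large sets of designs. \emph{Journal of Combinatorial Theory, Series A}, 176:105286, 2020.

\bibitem{MR02} M.~Molloy and B.~Reed. \emph{Graph Colouring and the Probabilistic Method}. Springer, 2002.

\bibitem{RS89} D.~K.~Ray-Chaudhuri and N.~M.~Singhi. $q$-analogues of $t$-designs and their existence. \emph{Linear Algebra and its Applications}, 114/115:57--68, 1989.

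\bibitem{Tei87} L.~Teirlinck. Non-trivial $t$-designs without repeated blocks exist for all $t$. \emph{Discrete Mathematics}, 65:301--311, 1987.

\bibitem{Tho87} S.~Thomas. Designs over finite fields. \emph{Geometriae Dedicata}, 24:237--242, 1987.

\bibitem{Wil74} R.~M.~Wilson. Constructions and uses of pairwise balanced designs. \emph{Mathematical Centre Tracts}, 55:18--41, 1974.

\bibitem{XF22} L.~Xu and T.~Feng. The chromatic index of finite projective spaces. arXiv:2206.00900.

\end{thebibliography}
\end{document}
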